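# Isoparametric hypersurfaces in irreducible compact symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a simply connected irreducible compact symmetric space of rank at least two which is not a group. We prove that every isoparametric hypersurface of $N$ is homogeneous, unless $N$ is $\widetilde G_2(\mathbb R^{4n})$, $SO(2n)/U(n)$, $SU(2n)/Sp(n)$ or $E_6/F_4$. Each of these spaces contains inhomogeneous examples. The result follows from a structure theorem for isoparametric hypersurfaces in compact simple Lie groups. In particular, $E_7$, $E_8$ and their symmetric quotients contain no isoparametric hypersurface.

## 1. Introduction

Let $N$ be a simply connected symmetric space of compact type. An *isoparametric hypersurface* in $N$ is a compact connected hypersurface whose nearby parallel hypersurfaces have constant mean curvature. These are the equifocal hypersurfaces of Terng and Thorbergsson [TT, HLO]. The parallel sets of such a hypersurface form an *isoparametric foliation*.

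**Previous results.** Kollross [Ko] classified the homogeneous examples in irreducible spaces. In rank one the classification is now complete: see [Chi, QT] for spheres, [DV, DG, DK] for $\mathbb CP^n$ and $\mathbb HP^n$, and [DMR] for the Cayley plane. Higher codimension is governed by the homogeneity and hyperpolarity theorems of Christ, Lytchak and Wiesendorf [Chr, Ly, Wi]. As pointed out in [DMR], the remaining case is codimension one in higher rank.

In that case, Tang [Ta] restricted the multiplicities in rank two. Ge, Qian and Tang [GQT] proved that the curvature-adapted examples have finitely many diffeomorphism types. Krannich, Lytchak and Radeschi [KLR] proved a general finiteness theorem without that hypothesis. The foliations are known to be algebraic [MS], and there are classification results for $S^n\times S^n$ [Ur, Wa]. To my knowledge, no classification was known in any irreducible space of rank at least two.

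**Theorem A.** *Let $N$ be irreducible, of rank at least two, and not a Lie group. Then $N$ contains an inhomogeneous isoparametric hypersurface if and only if it is one of*
$$\widetilde G_2(\mathbb R^{4n})\ (n\ge2),\qquad SO(2n)/U(n)\ (n\ge4),\qquad SU(2n)/Sp(n)\ (n\ge3),\qquad E_6/F_4 .$$

An isoparametric foliation of $G/K$ lifts to $G$, and we deduce Theorem A from the following result.

**Theorem B.** *Let $\mathcal F$ be an isoparametric foliation of a compact simply connected simple Lie group $G$ of rank at least two. Possibly after applying $g\mapsto g^{-1}$, one of the following holds.*

1. *$\mathcal F$ is pulled back from a rank one symmetric space $G/H$. This includes $S^6=G_2/SU(3)$ and $S^7=Spin(7)/G_2$.*
2. *$G=SU(3)$, and the leaves are the conjugacy classes twisted by an outer automorphism.*
3. *$\mathcal F$ is pulled back from one of the orbits $G/H\subset V_0$ below, where it consists of the level sets of a polynomial on $V_0$ of degree at most two.*

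| $G$ | real representation $V_0$ | $G/H$ |
|---|---|---|
| $Spin(2n)$, $n\ge4$ | $\mathfrak{so}(2n)$ | $\widetilde G_2(\mathbb R^{2n})$ or $SO(2n)/U(n)$ |
| $SU(2n)$, $n\ge3$ | highest weight $\omega_2+\omega_{2n-2}$ | $G_2(\mathbb C^{2n})$ or $SU(2n)/Sp(n)$ |
| $E_6$ | highest weight $\omega_1+\omega_6$ | $E_6/Spin(10)U(1)$ or $E_6/F_4$ |

**Corollary C.** *An irreducible $N$ contains an isoparametric hypersurface if and only if it admits an isometric action of cohomogeneity one.*

Together with the results quoted above and Remark 8.2, these theorems complete the classification in all irreducible spaces except $\widetilde G_2(\mathbb R^{16})$, the last three entries of Theorem A, and the groups in the table. In those spaces the problem is reduced to the polynomials of degree at most two in (3). I do not enumerate these polynomials.

The unit normals of $\mathcal F$ lie in one adjoint orbit (§2). We determine the possible orbits using K-theory and the homology of $\Omega G$ (§§3–5). We then factor the leading term of the defining function (§§6–7).

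## 2. The normal orbit and the symbol

Fix $G$ and $\mathcal F$ as in Theorem B. By [TT, Theorem 1.6] there are two focal submanifolds $M_\pm$, of codimensions $m_\pm+1\ge2$. A regular leaf $M$ is a tube around each of them. The normal geodesics are closed, have a common length, and have their focal points alternately on $M_+$ and $M_-$.

Put $m=m_++m_-$, and scale the metric so that $d(M_+,M_-)=\pi$. Let $t=d(\cdot,M_+)$ and $f=\cos t$. Then $f$ is smooth and $|\nabla f|^2=1-f^2$.

We identify $T^*G=TG=G\times\mathfrak g$ by left translation. Weights are regarded as vectors in $\mathfrak t$, and we use Bourbaki's numbering.

The unit velocity vectors of the normal geodesics form a compact connected Lagrangian submanifold $\mathcal L\subset G\times\mathfrak g$. Over the regular set it is the graph of $\pm dt$. The function $z=e^{\pm it}$ extends smoothly to $\mathcal L$. It satisfies $\operatorname{Re}z=f$ and $dz=iz\theta$, where $\theta$ is the canonical one-form.

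**Lemma 2.1.** *There is an adjoint orbit $X=-X$ with $\mathcal L\subset G\times X$. If $(g,\eta)\in\mathcal L$ and $h$ lies in the centralizer $G_\eta$, then $(gh,\eta)\in\mathcal L$ and*
$$z(gh,\eta)=z(g,\eta)\chi_\eta(h),$$
*where $\chi_\eta$ is a character with differential $i\langle\eta,\cdot\rangle$.*

*Proof.* The directions of closed geodesics of a given length form finitely many adjoint orbits, and $\mathcal L$ is connected. This gives $X$. A closed Lagrangian contained in the coisotropic submanifold $G\times X$ is a union of characteristic leaves, and these leaves are the sets $gG_\eta\times\{\eta\}$. Now integrate $dz=iz\theta$ along them. ∎

Thus the dominant element $\Lambda\in X$ is a weight, and $|\Lambda|=1$. We use the following notation.

- $S$ is the set of nodes $i$ with $k_i=\langle\Lambda,\alpha_i^\vee\rangle>0$.
- $X$ carries its Kähler structure as a flag manifold, and $d=\dim_{\mathbb C}X$.
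- $\mathfrak n=T_\Lambda X$ is a unitary $G_\Lambda$-module. Its weights are the positive roots not orthogonal to $\Lambda$, and their sum is $2\rho_S$.
- $c_i=\langle2\rho_S,\alpha_i^\vee\rangle$ and $2\rho=\sum r_i\alpha_i$.

By symplectic reduction,
$$L=\{(\mathrm{Ad}_g\eta,\eta):(g,\eta)\in\mathcal L\}$$
is a compact connected Lagrangian submanifold of $X\times\overline X$. It is an analogue of Palmer's Gauss image [Pa]. Let $\Gamma_g=\{(\mathrm{Ad}_g\eta,\eta):\eta\in X\}$. The kernel of the differential of $\mathcal L\to G$ at $(g,\eta)$ is identified with $TL\cap T\Gamma_g$. Hence
$$\dim(TL\cap T\Gamma_g)=m_\pm\ \text{ if }z(g,\eta)=\pm1,\quad\text{and it is }0\text{ otherwise.}\tag{2.1}$$
Replacing $g$ by $gh$ with $h\in G_\eta$ keeps the point of $L$ fixed. It moves $T\Gamma_g$ by the isotropy action of $h$ on one summand of $\mathfrak n\oplus\overline{\mathfrak n}$.

**Lemma 2.2.** $m\Lambda=4\rho_S$.

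*Proof.* Let $\mu$ be a dominant element of the coroot lattice with centralizer $G_\Lambda$. For $(g,\Lambda)\in\mathcal L$, the loop $s\mapsto T\Gamma_{g\exp 2\pi s\mu}$ has Maslov index $2\langle2\rho_S,\mu\rangle$, and all its crossings have the same sign. By (2.1) its total crossing multiplicity with $TL$ is $m\langle\Lambda,\mu\rangle$. Such $\mu$ span the centre of $\mathfrak g_\Lambda$. ∎

Let $R_\kappa$ be the space of matrix coefficients of the irreducible representation with highest weight $\kappa$.

**Lemma 2.3.** *We have $f\in R_\Lambda+R_0$ and $f^2\in R_{2\Lambda}+R_\Lambda+R_0$.*

*Proof.* By Lemma 2.1 the shape operator of $M$ vanishes on $\mathfrak g_\eta\cap\eta^\perp$. The Jacobi equation then shows that the Jacobian of the normal exponential map is a trigonometric polynomial in $t$. Its frequencies are at most $\langle2\rho_S,\Lambda\rangle=m/2$. Its known zeros therefore force it to be a multiple of
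$$\sin^{m_+}(t/2)\cos^{m_-}(t/2).\tag{2.2}$$
It follows that $f-c$ is a Laplace eigenfunction for some constant $c$, with eigenvalue $1+m/2=\langle\Lambda,\Lambda+2\rho\rangle$. In particular $f$ extends to $G_{\mathbb C}$. For every invariant polynomial $p$ of even degree $j$ we have $p(df)=p(\Lambda)(1-f^2)^{j/2}$.

Let $\mu$ be generic and dominant, and let $\kappa$ maximize $\langle\kappa,\mu\rangle$ among the highest weights occurring in $f$. For generic $a,b\in G_{\mathbb C}$, consider the logarithmic differential of $Y\mapsto f(ae^{-is\mu}e^Yb)$ at $0$. As $s\to\infty$, it converges to a functional which equals $i\kappa$ on $\mathfrak t$ and vanishes on the negative root spaces. Thus $p(\kappa)=p(\Lambda)$ for all even invariants. Since $X=-X$, we get $\kappa=\Lambda$.

Hence every highest weight $\kappa$ occurring in $f-c$ satisfies $\langle\kappa,\mu\rangle\le\langle\Lambda,\mu\rangle$ for all dominant $\mu$. It also satisfies $|\kappa+\rho|=|\Lambda+\rho|$. Taking $\mu=\kappa+\rho$ gives $\kappa=\Lambda$.

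Finally, some monic quadratic polynomial in $f$ is an eigenfunction with eigenvalue $4+m=\langle2\Lambda,2\Lambda+2\rho\rangle$. Among the constituents of $V_\Lambda\otimes V_\Lambda$, only $V_{2\Lambda}$ has this eigenvalue. ∎

Write $f(g)=c+\operatorname{tr}(A\pi_\Lambda(g))$, and embed $X$ in $\mathbb P(V_\Lambda)$ as the orbit of highest weight lines. The *symbol* of $f$ is
$$\Phi(x,y)=\langle Ax,y\rangle .$$
It is a holomorphic section of a Hermitian line bundle on $X\times\overline X$, and it determines $A$. Since $f$ is real, $|\Phi|$ is invariant under the antiholomorphic *antipodal map* $(\eta_1,\eta_2)\mapsto(-\eta_1,-\eta_2)$.

**Lemma 2.4.** *$L$ is the set where $|\Phi|$ is maximal.*

*Proof.* For $\eta\in X$, the function $s\mapsto f(g\exp s\eta)$ is periodic, has frequencies in $[-1,1]$, and is bounded by $1$. Its $e^{is}$-coefficient has modulus $|\Phi|(\mathrm{Ad}_g\eta,\eta)$. Averaging with alternating signs over $s_0+\pi\mathbb Z$ shows that this modulus is at most $1/2$. Equality holds exactly when the geodesic runs from $M_+$ to $M_-$ in time $\pi$, that is, when it is normal. ∎

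## 3. A K-theoretic obstruction

Let $H$ be compact and simply connected. A unitary representation $W$ of $H$ defines a class $\beta(W)\in K^{-1}(H)$. The map $\beta$ is additive, and $\beta(W\otimes W')=\dim W\,\beta(W')+\dim W'\,\beta(W)$. By Hodgkin's theorem [Ho], $K^*(H)$ is the exterior algebra over $\mathbb Z$ on the classes of the fundamental representations.

**Lemma 3.1.** *Let $H\to G_\Lambda$ be a homomorphism.*

(a) *$\beta(\mathfrak n)=\beta(\mathfrak n^*)$ in $K^{-1}(H)$.*

(b) *Suppose that all representations of $H$ are self-dual, and that $\mathfrak n$ is a sum of trivial and quaternionic fundamental representations. Then each of the latter has even multiplicity.*

*Proof.* Take $(g,\Lambda)\in\mathcal L$ with $z\ne\pm1$. The character $\chi_\Lambda$ is trivial on $H$. By (2.1), all the spaces $T\Gamma_{gh}$, $h\in H$, are transverse to one fixed Lagrangian. So the map $H\to U(2d)/O(2d)$ defined by $\mathfrak n\oplus\mathbb C^d$ is null-homotopic. By homotopy lifting, $\beta(\mathfrak n)$ is the complexification of a class in $KO^{-1}(H)$. This gives (a).

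For (b), suppose a fundamental representation $W_1$ has odd multiplicity, and let $W_2,\dots,W_l$ be the others. The product $\beta(\mathfrak n)\beta(W_2)\cdots\beta(W_l)$ is an odd multiple of the top class. Its integral over the framed manifold $H$ is therefore odd.

Each $\beta(W_i)$ comes from $KO^{-1}$ or from $KO^{-5}$, and $\beta(\mathfrak n)$ comes from both. Hence, for some $j$, an odd element of $K^*(\mathrm{pt})$ comes from both $KO^j(\mathrm{pt})$ and $KO^{j-4}(\mathrm{pt})$. This is impossible. ∎

## 4. The loop group

Translate $\mathcal F$ so that $1\in M$ and the shortest geodesic $\gamma_0$ from $1$ to $M_+$ has direction $\Lambda$. Let $t_0$ be its length. Let $F$ and $F_\pm$ be the spaces of paths from $1$ to $M$ and to $M_\pm$.

Up to homotopy, $F\to F_\pm$ are sphere bundles whose double mapping cylinder is contractible. So
$$\widetilde H^*(F)=\widetilde H^*(F_+)\oplus\widetilde H^*(F_-).\tag{4.1}$$
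By Morse theory, $F_+$ has one cell in each of the dimensions $0,m_-,m,m+m_-,2m,\dots$. The cell of dimension $am$ belongs to the normal geodesic of length $t_0+2\pi a$.

We use three known results.

**Grove–Halperin** [GH, Theorems 1.3 and 1.8]. The space $F$ is nilpotent, its homology has no odd torsion, and its rational homotopy type is one of the following.

- (T1) $S^{m_+}\times S^{m_-}\times\Omega S^{m+1}$.
- (T2) $S^1\times S^{2m-1}\times\Omega S^{2m+1}$. Here $m$ is even, the multiplicities are $1$ and $m-1$, and a focal normal bundle of rank $m$ is non-orientable.
- (T3) $S^3\times S^3\times\Omega S^7$. Here $m_\pm=1$.
- (T4) $Y\times\Omega S^{la+1}$. Here $m_\pm=a$ is even, $l\in\{1,3,4,6\}$, and $H^*(Y;\mathbb Q)$ is generated in degree $a$ and has top degree $la$.

In particular, by (4.1), $H_n(F_+;\mathbb Z)=\mathbb Z$ whenever $6m$ divides $n$.

**Schubert varieties** [PS, Chapter 8; Gi]. Each dominant $\mu$ in the coroot lattice gives a projective variety $Z_\mu\subset\Omega G$ of complex dimension $\langle2\rho,\mu\rangle$. The energy on $Z_\mu$ is maximal exactly at the conjugates of the loop $\exp2\pi s\mu$, and these are smooth points. The Pontryagin product satisfies $[Z_\mu][Z_{\mu'}]=[Z_{\mu+\mu'}]$.

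**Geometric Satake** [Gi; YZ, §5]. The intersection cohomology of $Z_\mu$ is the representation of the Langlands dual group $G^\vee$ with highest weight $\mu$. The generator of $H^2(\Omega G)$ acts on it as $E=\sum d_iE_i$. Here the $E_i$ are Chevalley generators, and $d_i\in\{1,2,3\}$ is the squared length of $\alpha_i^\vee$ relative to a short coroot. A primitive class $x\in H^{2e}(\Omega G;\mathbb Q)$ acts as an element of $\mathfrak g^\vee$ of height $e$ commuting with $E$. Consequently
$$\langle\exp x,[Z_\mu]\rangle=\pm\prod_i\Delta_i^{\langle\alpha_i,\mu\rangle}.\tag{4.2}$$
Here $\Delta_i$ is the coefficient of $\exp x$ from the lowest to the highest weight vector of the $i$-th fundamental representation of $\mathfrak g^\vee$, in Chevalley's normalization.

Let $j:\Omega G\to F_+$ be concatenation with $\gamma_0$, and let $h_G$ be the Coxeter number.

**Proposition 4.1.** *The image of $j^*$ in rational cohomology is $\mathbb Q[x]$, for a non-zero primitive class $x$ of degree $2e$. In particular $e$ is an exponent of $G$. Moreover:*

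(a) *$2e$ is the degree of the polynomial generator of the loop space factor of $F$.*

(b) *$\Delta_i\neq0$ exactly when $i\in S$. For such $i$, $e$ divides both $r_i$ and $c_i$.*

(c) *$|\Delta_i|^{1/r_i}$ is the same for all $i\in S$.*

(d) *Let $p$ be an odd prime such that $G$ has no $p$-torsion and $ep\ge h_G$. Then the Steenrod operation $P^1$ kills a non-zero class of degree $2e+1$ in the indecomposable quotient of $H^*(G;\mathbb F_p)$.*

*Proof.* We begin with an argument of Bott–Samelson type [BS]. Let $\mu=a\Lambda$ lie in the coroot lattice, with $6\mid a$. By Lemma 2.2, $Z_\mu$ has real dimension $am$.

Parametrize the concatenation in the time ratio $2\pi a:t_0$. Then $j(Z_\mu)$ lies in the energy sublevel of the critical geodesic of index $am$. It passes through that geodesic exactly once, and is immersed there. The Hessian is non-positive on its tangent space, which is therefore transverse to the positive eigenspace. So the cycle has degree $\pm1$ on the cell, and
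$$j_*[Z_{a\Lambda}]\ \text{ generates }\ H_{am}(F_+;\mathbb Z)=\mathbb Z.\tag{4.3}$$

The group $\Omega G$ is homotopy commutative and acts on $F_+$ up to homotopy. So the image of $j^*$, over any field, is a Hopf subalgebra. By (4.3) it is non-trivial. Over $\mathbb Q$ it is a polynomial algebra on primitive classes, and it has only one generator because the Betti numbers of $F_+$ are bounded.

(a) The class $x$ comes from a class on $F$ which is not nilpotent and is non-zero on $\pi_{2e}(F)$. Now inspect (T1)–(T4).

(b) By (4.2) and (4.3), $\Delta_i\ne0$ for $i\in S$. The highest and lowest weights of the $i$-th fundamental representation differ in height by $r_i$. Hence $e\mid r_i$.

Next we use an observation of Peterson. Write $\exp x\in B^-wB^-$, where $B^-$ is the negative Borel subgroup of $G^\vee$. Since $\exp x$ centralizes $E$, the element $w$ sends every simple root to a simple or a negative root. This forces $w=w_Jw_0$, where $w_J$ is the longest element for some set $J$ of nodes. Then $\Delta_i\ne0$ exactly on the complement $S'$ of $J$. In particular $S\subset S'$.

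Let $\mu$ be a large multiple of $\rho_{S'}$. The class $j_*[Z_\mu]$ is non-zero and has dimension $4|\rho_{S'}||\mu|$. It lies in the sublevel of length $t_0+2\pi|\mu|$. The cells of that sublevel have dimension at most $m|\mu|+m=4|\rho_S||\mu|+m$. Hence $|\rho_{S'}|\le|\rho_S|$. Since $\rho_S$ is an orthogonal projection of $\rho_{S'}$, we get $S'=S$.

Finally let $\epsilon$ be a primitive $e$-th root of unity. The element $\rho(\epsilon)$ of the adjoint group $G^\vee$ centralizes $\exp x$. It therefore centralizes the representative of $w$ in the Bruhat decomposition of $\exp x$. Since $\rho-w\rho=2\rho_S$, this says $(2\rho_S)(\epsilon)=1$, that is, $e\mid c_i$.

(c) Let $\mu$ be dominant, in the coroot lattice, and supported in $S$. Choose a dominant $\mu'$ with $\mu+\mu'=a\Lambda$ as in (4.3). Then $[Z_{\mu'}]\cdot j_*[Z_\mu]$ generates $\mathbb Z$. So $j_*[Z_\mu]$ generates its homology group, which is infinite cyclic. Any two such classes of the same dimension therefore agree up to sign. Now apply (4.2).

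(d) The space $F_+$ has no $p$-torsion. So the image of $j^*$ mod $p$ lies in the reduction $R$ of $\mathbb Q[x]\cap H^*(\Omega G;\mathbb Z)$. The Hopf algebra $R$ has Poincaré series $1/(1-s^{2e})$. By Borel's structure theorem applied to its dual, its primitives have degrees of the form $2ep^i$.

The primitives of $H^*(\Omega G;\mathbb F_p)$ are identified by suspension with the indecomposables of $H^*(G;\mathbb F_p)$. Their degrees are less than $2h_G\le 2ep$. So all primitives of $R$ have degree $2e$.

A non-zero element $y$ of lowest positive degree in the image of $j^*$ is primitive. The class $P^1y$ is also primitive and lies in that image. Hence $\deg y=2e$ and $P^1y=0$. ∎

## 5. The possible normal orbits

**Proposition 5.1.** *One of the following cases holds. In each of them, all $c_i$ with $i\in S$ have a common value $\iota$.*

| case | $G$ | $S$ | $\iota$ |
|---|---|---|---|
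| Q | $Spin(n)$ or $G_2$ | $X$ is a quadric | $d$ |
| A1 | $SU(n)$, $n\ge3$ | $\{1,n-1\}$ | $n-1$ |
| A2 | $SU(2n)$, $n\ge3$ | $\{2,2n-2\}$ | $2n-2$ |
| C | $Sp(n)$, $n\ge3$ | $\{2\}$ | $2n-1$ |
| D | $Spin(2n)$, $n\ge4$ | $\{2\}$ | $2n-3$ |
| E | $E_6$ | $\{1,6\}$ | $8$ |
| F | $F_4$ | $\{4\}$ | $11$ |
| Z | $Sp(3)$ | $\{1,3\}$ | $3$ |

Case Q includes the spinor quadrics of $Spin(7)$ and $Spin(8)$. Case Z will be excluded in §6.

*Proof.* **The case $e=1$.** We may take $x=E$. The element $\sum\sqrt{r_i}E_i$ and its transpose generate a principal $\mathfrak{sl}_2$-triple. So its exponential has lowest-to-highest coefficients $\pm1$.

Conjugating by the torus shows that (4.2) has modulus $\prod(d_i/\sqrt{r_i})^{n_i}$, where $\mu-w_0\mu=\sum n_i\alpha_i^\vee$. By 4.1(b) and (c), $S$ contains every node and $r_i/d_i^2$ is constant.

This fails for $B_2$ and $G_2$, where $r=(3,4)$ and $r=(10,6)$. Every other diagram has an end node, say $1$, joined by a simple edge to a node $2$. The equations $2r_1-r_2=2$ and $r_1=r_2$ give $r_1=2$. So $G=SU(3)$, which is case A1. From now on $e\ge2$.

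**Exceptional groups.** The data are as follows.

| $G$ | exponents $>1$ | $(r_i)$ |
|---|---|---|
| $G_2$ | 5 | 10, 6 |
| $F_4$ | 5, 7, 11 | 16, 30, 42, 22 |
| $E_6$ | 4, 5, 7, 8, 11 | 16, 22, 30, 42, 30, 16 |
| $E_7$ | 5, 7, 9, 11, 13, 17 | 34, 49, 66, 96, 75, 52, 27 |
| $E_8$ | 7, 11, 13, 17, 19, 23, 29 | 92, 136, 182, 270, 220, 168, 114, 58 |

By the quasi-regular decompositions of Mimura and Toda [MT], $P^1$ is non-zero on the generator of degree $2e+1$ in these cases:

- $p=h_G-e$ and $e=5,7$, for $F_4$, $E_6$ and $E_7$;
- $p=h_G-e$ and $7\le e\le19$, for $E_8$;
- $p=5$ and $e=4$, for $E_6$.

These exponents are excluded by 4.1(d). For the others we use $e\mid r_i$ and the invariance of $S$ under $-w_0$. This leaves the cases Q, E, F and the following.

| $G$, $S$ | $H$ | non-trivial part of $\mathfrak n$ |
|---|---|---|
| $E_7,\{7\}$ | $E_6$ | $27$ |
| $E_7,\{3\}$ | $SU(6)$ | $15+15+\overline{15}$ |
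| $E_7,\{6\}$ | $Spin(10)$ | $16+16+10$ |
| $E_8,\{1\}$ | $Spin(14)$ | $64+14$ |
| $E_6,\{2\}$ | $Sp(3)\subset SU(6)$ | $\wedge^3\mathbb C^6=14+6$ |
| $E_7,\{1\}$ | $Spin(12)$ | $32$ |
| $E_8,\{8\}$ | $E_7$ | $56$ |

The first four rows violate 3.1(a), and the last three violate 3.1(b).

**Classical groups.** Apart from the Euler generator of $Spin(2n)$, which has $e=h_G/2$, the generators satisfy $P^1x_{2e+1}=e\,x_{2e+2p-1}$. So by 4.1(d), unless $e=h_G/2$ in type $D$, there is no odd prime $p\nmid e$ with $h_G/e\le p\le h_G-e$. It follows that
$$h_G\le2e+1.\tag{5.1}$$
Indeed, if $2e+2\le h_G\le3e$, a prime factor of the odd one of $e+1,e+2$ is such a prime. If $h_G>3e$, Bertrand's postulate supplies one.

Let $G=SU(n)$. Then $G_\Lambda$ has blocks of sizes $n_1,\dots,n_s$, forming a palindrome, and the $c_i$ are the sums $n_j+n_{j+1}$. Applying 3.1(a) to an $SU(3)$ inside a block shows that only a middle block can have size greater than $2$. By 3.1(b), a block of size $2$ forces $n$ to be even. For $s\le3$ this gives the cases Q, A1 and A2.

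Suppose $s\ge4$. Then $e\mid n_1+n_2$ and (5.1) give $e=n_1+n_2$ and $n\in\{2e,2e+1\}$. The possible block sequences are $(1,1,1,1)$, $(1,1,1,1,1)$ and $(2,2,2,2)$. The first has $e=2\nmid r_1=3$. The other two are excluded by the prime $p=3$.

Now let $G$ be $Sp(n)$, or a spin group in dimension at least $7$, of rank $n$. Let $n_1,\dots,n_s$ be the sizes of the unitary blocks of $G_\Lambda$, counting a factor $SO(2)$ as a block of size one.

Consider a block of size $q\ge3$, followed by a space of dimension $b$ in the standard representation. For an $SU(3)$ in this block, the coefficients of $\beta(\mathbb C^3)$ and $\beta(\overline{\mathbb C^3})$ in $\beta(\mathfrak n)$ differ by $b+q-4$ in the orthogonal case and by $b+q+4$ in the symplectic case. So all blocks have size at most $2$, except possibly a last orthogonal block with $(q,b)=(3,1)$ or $(4,0)$.

If $s=1$, then 3.1(b) excludes $n_1=1$ for $Sp(n)$ and $n_1=2$ for $Spin(2n+1)$. The cases Q, C and D remain.

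If $s\ge2$, then $e\mid n_1+n_2\le n$, and (5.1) leaves the following possibilities.

- *Types $B_n$ and $C_n$.* Here $e=n=n_1+n_2$ is odd. In type $B$ we have $c_n=2n_2$, which is not divisible by $n$. In type $C$ we have $c_n=n_2+1$, which gives case Z.
- *Type $D_n$ with $e=n=n_1+n_2$.* Here $n$ is odd, and it does not divide $c_n=2n_2-2$.
- *Type $D_n$ with $e=n-1=n_1+n_2$.* Here $c_n=n_2+1$. So $G=Spin(8)$, $e=3$ and $S=\{1,3,4\}$.

In the last case, $x$ is a combination of the three root vectors of height three, with real coefficients $a,b,c$. The condition $[E,x]=0$ reads $a\pm b\pm c=0$. The numbers $\Delta_1,\Delta_3,\Delta_4$ are $\pm ab,\pm ac,\pm bc$. By 4.1(b) and (c), $|a|=|b|=|c|\ne0$. This is a contradiction. ∎

By Lemma 2.2 we can now write
$$\Lambda=k\Lambda_0,\qquad\Lambda_0=\sum_{i\in S}\omega_i,\qquad km=2\iota .$$

**Lemma 5.2.** *In the cases A2, C, D and E we have $e=\iota$ and $k\le2$. The fibre $F$ has type (T2) if $k=2$ and $\iota$ is even, and type (T1) otherwise.*

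*Proof.* We know that $e\ge2$ and $e\mid\iota$. Proper divisors are excluded by (5.1), and for $E_6$ the value $e=4$ was excluded above. So $2e=km$, and $\iota\ge4$. By 4.1(a), it remains only to exclude (T4) with $l=2k$. We adapt an argument of Münzner [Mü].

Let $\tau_\pm$ be the antipodal maps of the sphere bundles $M\to M_\pm$. They also act on $F$. The product $\tau_+\tau_-$ is the normal geodesic flow for time $\pm2\pi$.

Since $\Lambda_0$ is indivisible, $\exp2\pi k\eta$ lies in the identity component $G'_\eta$ of $\ker\chi_\eta$. The cosets $gG'_\eta$ fibre $M$, and they have no rational homotopy in even degrees. So $(\tau_+\tau_-)^k$ acts trivially on $\pi_a(M)\otimes\mathbb Q$.

The classes in $H^a(F;\mathbb Q)$ are nilpotent, so they vanish on $\Omega G$. Hence $\pi_a(F)\otimes\mathbb Q$ injects into $\pi_a(M)\otimes\mathbb Q$. Thus $\tau_\pm$ generate a group $\Gamma$ of order at most $2k=l$ on $H^a(F;\mathbb Q)$.

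An invariant class of positive degree comes from both $F_+$ and $F_-$, so it vanishes by (4.1). Expanding $\prod_{\gamma\in\Gamma}(y-\gamma y)=0$ now gives $y^l=0$ for every $y\in H^a(F;\mathbb Q)$. This contradicts (T4). ∎

## 6. Factoring the symbol

For a proper set $I$ of nodes, let $G_I\subset G_{\mathbb C}$ be the corresponding semisimple subgroup, and let $X_I\subset X$ be its orbit through $\Lambda$. Let $\mu$ be dominant and orthogonal exactly to the simple roots in $I$. For $a,b\in G_{\mathbb C}$ put
$$f_I(g)=\lim_{s\to\infty}e^{-s\langle\Lambda,\mu\rangle}f(age^{-is\mu}b),\qquad g\in G_I .$$
Since $\langle\Lambda,\mu\rangle>0$, Lemma 2.3 gives
$$f_I\in R_\Lambda(G_I),\qquad f_I^2\in R_{2\Lambda}(G_I).\tag{6.1}$$
The symbol of $f_I$ is the restriction of $\Phi$ to a translate of $X_I\times\overline{X_I}$, and every translate arises in this way.

**Lemma 6.1.** *Let $\varphi$ be a function on $SL_2(\mathbb C)$ with $\varphi\in R_{k\omega}$ and $\varphi^2\in R_{2k\omega}$. Then its symbol is the product of a form in one of the two variables and the $k$-th power of a linear form in the other.*

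*Proof.* Extend $\varphi$ to a homogeneous polynomial of degree $k$ on $M_2(\mathbb C)$. Both $\varphi$ and $\varphi^2$ are harmonic, so $\nabla\varphi$ is null. Differentiating shows that the Hessian determinant vanishes.

By the Gordan–Noether theorem [GN], a form in at most four variables with vanishing Hessian is constant in some direction. If that direction is not null, apply the theorem again on its orthogonal complement. In either case $\varphi$ is constant in a null direction.

In suitable coordinates we then have $\varphi_1\varphi_4=\varphi_2\varphi_3$ and $\varphi_4=0$. So $\varphi_2=0$ or $\varphi_3=0$. Thus $\varphi$ depends on only one row or only one column of the matrix, which is the assertion. ∎

A *slot* is a node $i\in S$ together with one of the two factors of $X\times\overline X$. Its *lines* are the translates of $X_{\{i\}}\cong\mathbb P^1$ in that factor. Every divisor has a degree in each slot, and $\Phi$ has degree $k$ in all of them.

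Suppose two slots lie in different factors, or belong to non-adjacent nodes. Their lines then span a homogeneous family of surfaces $\mathbb P^1\times\mathbb P^1$. We have the following fact.

> $(*)$ If an irreducible divisor $D$ meets the general such surface in a union of rulings, then $D$ has degree zero in one of the two slots.

Indeed, the pairs consisting of a point of $D$ and a surface through it form an irreducible variety. So the ruling through the point which lies in $D$ can always be taken in the same slot. Every line of that slot which meets $D$ then lies in $D$, so a general line misses $D$.

Apply Lemma 6.1 to $I=\{i\}$. By Kleiman's transversality theorem, the irreducible factors of $\Phi$ restrict to squarefree and coprime forms on a general surface. Together with $(*)$ this gives:

> $(**)$ For each $i\in S$, one of the two slots at $i$ occurs in only one irreducible factor $\Phi_i$ of $\Phi$. This factor has multiplicity $k$. It has degree one in that slot and degree zero in the other slot at $i$.

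**Lemma 6.2.** *Suppose $S$ consists of two non-adjacent nodes. Then $\Phi$ has a factor $\ell^k$, where $\ell$ has degree one in a single slot and degree zero in the other three.*

*Proof.* Let $S=\{i,j\}$. The factor $\Phi_i$ has multiplicity $k$, so its degrees are at most one. By Lemma 6.1 and $(*)$ it involves at most one slot at $j$. If it involves none, we are done.

Otherwise $\Phi=\Phi_i^k\Psi$, where $\Psi$ involves only the remaining two slots. By $(*)$, $\Phi_i$ restricts to a non-degenerate bilinear form on a general translate of $X_S\times\overline{X_S}$. After transposing $g_1$ or $g_2$ if necessary, we can therefore write
$$f_S(g_1,g_2)=\varphi(g_1Cg_2),$$
where $C\in SL_2(\mathbb C)$ and the symbol of $\varphi$ is the restriction of $\Psi$. By (6.1), Lemma 6.1 applies to $\varphi$. The argument that gave $(**)$ now gives the required factor of $\Psi$. ∎

**Proposition 6.3.** *Case Z does not occur. In the other cases, possibly after inversion, one of the following holds.*

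(i) *We have*
$$f(g)=c+\langle\pi_\Lambda(g)v^k,u\rangle,\tag{6.2}$$
*where $v$ is a real vector in $V_{\Lambda_0}$ and $v^k$ is its Cartan power. In the cases A2 and E, and in A1 with $n\ge4$, we can take $v$ to be the Cartan product $\ell\bar\ell$. Here $\ell$ lies in $\wedge^2\mathbb C^{2n}$, $\mathbb C^{27}$ or $\mathbb C^n$ respectively.*

(ii) *$G=SU(3)$ and $\Phi=(\Phi_1\Phi_2)^k$. The two factors are irreducible, are exchanged by the antipodal map, and each pairs a slot at node $1$ with the slot at node $2$ in the other copy of $X$.*

*Proof.* Inversion exchanges the two copies of $X$. The antipodal map permutes the irreducible factors of $\Phi$, and acts on the slots by $-w_0$. Formula (6.2) says that $\Phi$ is a section on $X$ times the $k$-th power of a linear section on $\overline X$. In such a factorization $v$ is real up to scale, by antipodal invariance.

If $|S|=1$, then (i) is $(**)$.

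In case Z, the factor $\ell$ of Lemma 6.2 would define an antipodally invariant hyperplane in $V_{\omega_1}$ or $V_{\omega_3}$. This is impossible, because both representations are quaternionic.

In the other cases with two non-adjacent nodes, $\ell$ and its antipodal image fill both slots of one copy of $X$. This gives (i).

For $SU(3)$, take $\Phi_1$ from $(**)$ and let $\Phi_2$ be its antipodal image. If $\Phi_1$ involves only one copy of $X$, we get (i). Otherwise we get (ii). ∎

## 7. Proof of Theorem B

In the situation (6.2), Lemma 2.4 gives $L=L_1\times L_2$, where $L_1$ and $L_2$ are the maximum sets of $|u|$ and $|v|$ on $X$. Both are isotropic, so both have real dimension $d$. This determines $v$, by the following three dimension counts. When $k=1$, the first two apply to $u$ as well. Write $a=\dim_{\mathbb R}\mathbb K$ for $\mathbb K=\mathbb C,\mathbb H,\mathbb O$.

**(I) $SU(3)$ and the cases C, F.** Here $X$ is the space of oriented closed geodesics of $\mathbb KP^{n-1}$, and $d=a(n-1)-1$. The vector $v$ is a traceless Hermitian matrix. The function $|v|$ is the amplitude of the associated height function along the geodesic.

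Let $p$ and $q$ be the multiplicities of the largest and smallest eigenvalues of $v$. Then $L_2$ consists of the geodesics that meet both corresponding projective subspaces. Its dimension is $a(p-1)+a(q-1)+a-1$. Hence $p+q=n$, and $v$ has only two eigenvalues.

**(II) Case D.** Here $v\in\mathfrak{so}(2n)$ and $d=4n-7$. A point of $X$ is an oriented plane in a root subalgebra $\mathfrak{su}(2)$, and $|v|$ is the length of the projection of $v$ to that plane. So $L_2$ is a circle bundle over the set $Y\subset X$ where $\langle v,\cdot\rangle$ is maximal.

For dominant $v$, the set $Y$ is the orbit of the highest root direction under the centralizer of $v$. It must have complex dimension $2n-4$. The maximal proper centralizers give the quadric of dimension $2n-4$ and the Grassmannians $G_2(\mathbb C^j)$ with $j\le n$. It follows that the centralizer is locally $SO(2)\times SO(2n-2)$ or $U(n)$.

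**(III) The cases A2, E and 6.3(ii).** Let $J=\mathrm{Herm}_n(\mathbb K)$, where $\mathbb K$ is $\mathbb H$, $\mathbb O$ or $\mathbb C$ respectively. Then $J_{\mathbb C}$ is $\wedge^2\mathbb C^{2n}$, $\mathbb C^{27}$ or $M_3(\mathbb C)$. The manifold in question ($X$, or $X\times\overline X$ in the last case) consists of the pairs $(x_+,x_-)$ of orthogonal primitive tripotents in $J_{\mathbb C}$, up to phases. We must maximize
$$|\langle\ell,x_+\rangle\langle\ell,x_-\rangle|$$
for some $\ell\in J_{\mathbb C}$, and the maximum set must have dimension $a(2n-3)$.

We may assume $\ell=\sum s_ie_i$ for a Jordan frame $(e_i)$ of $J$, with $s_1\ge s_2\ge\dots\ge0$. Suppose $s_2>0$. On tripotents $T$ of rank two we have $\operatorname{Re}\langle\ell,T\rangle\le s_1+s_2$. Equality holds only on the orbit of $e_1+e_2$ under the stabilizer of $\ell$, and this orbit consists of idempotents of $J$.

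So the maximum of the product is $(s_1+s_2)^2/4$, and it is attained only at pairs of orthogonal primitive idempotents of $J$. These pairs form a connected manifold of dimension exactly $a(2n-3)$. The product is therefore constant on them, and all $s_i$ are equal.

Thus $\ell$ either has rank one or is a multiple of a unitary element.

**Conclusion of the proof.** In case 6.3(ii), $\ell$ has rank at least two because $\Phi_1$ is irreducible. So $\ell$ is a multiple of a unitary matrix. Then $f$ is invariant under conjugation twisted by an outer automorphism. This action has cohomogeneity one, which gives (2).

In the remaining cases $f$ descends to $G/H$, where $H$ is the stabilizer of $v$.

- In the cases Q, A1 and F, the space $G/H$ is a sphere, $\mathbb CP^{n-1}$ or $\mathbb OP^2$. This gives (1).
- In the cases A2, D and E, the counts (II) and (III) together with Lemma 5.2 give (3).
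- In case C, $H=Sp(p)\times Sp(q)$ with $p\le q$. If $p=1$ we have (1).

It remains to treat case C with $p\ge2$. We need the following lemma.

**Lemma 7.1.** *Suppose $f$ is invariant under $K\times H$, acting on the left and right, where $K$ and $H$ are symmetric subgroups of $G$. Then this action has cohomogeneity one.*

*Proof.* The action is hyperpolar [HPTT]. Let $g\exp\mathfrak a$ be a section through a generic point, and let $\eta\in\mathfrak a$ be the gradient of $t$ there. By Lemma 2.1,
$$f(g\exp Y)=\cos\big(t(g)+\langle\eta,Y\rangle\big),\qquad Y\in\mathfrak a .$$
So $\mathbb R\eta$ is invariant under the linear part of the Coxeter group of the principal orbits. Since $G$ is simple, that group is irreducible by Ewert's splitting theorem [Ew]. Hence $\mathfrak a=\mathbb R\eta$. ∎

If $k=1$, then by (I) the stabilizer of $u$ is some $Sp(p')\times Sp(q')$. The two-sided action has cohomogeneity $\min(p,q,p',q')$. So $\min(p',q')=1$, and (1) holds after inversion.

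Suppose $k=2$. Then $m=2n-1$, and $F\simeq_{\mathbb Q}S^{m_+}\times S^{m_-}\times\Omega S^{2n}$. The manifold
$$L_2=(S^{4p-1}\times S^{4q-1})/Sp(1)$$
is the set of unit matrices of rank one in $\mathbb H^{p\times q}$. Its two odd rational homotopy classes die in $X$, because the odd rational homotopy of $X$ lies in degrees $4n-5$ and $4n-1$.

Both classes come from $F$ under the Gauss map $F\to M\to L_2$. To see this, let $\alpha:S^j\to L_2$, $j\ge2$, be null-homotopic in $X$. There is a map $g:D^{j+1}\to G$ such that $\mathrm{Ad}_g\alpha$ is a constant point of $L_1$ on the boundary. Then $(g,\alpha)$ maps $S^j$ into $\mathcal L$, and the geodesic flow moves it into $M$.

On the other hand, the odd rational homotopy of $F$ is spanned by one class of degree $2n-1$ and by the images of the homotopy of the fibre spheres $S^{m_\pm}$. A fibre sphere maps to the unit sphere of a real linear space of matrices of rank at most one. Such matrices share a row space or a column space. So this sphere is null-homotopic in $L_2$, unless it is an entire $S^{4p-1}$ or $S^{4q-1}$.

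Since $m_\pm<2n-1\le4q-1$, a class of degree $4q-1$ can be reached only if $p=q$. In that case both fibre spheres are null-homotopic, so at most one of the two classes is reached. This contradiction proves Theorem B. ∎

## 8. Proof of Theorem A

Let $N=G/K$ carry an isoparametric foliation, and lift it to $G$. Case (2) of Theorem B cannot occur, because there $L$ is a graph and so is not invariant under $1\times K$. Hence $f$ is invariant, on the left or on the right, under a subgroup $H$ from (1) or (3).

Suppose $H$ acts on the left. If $H$ is symmetric, the foliation is homogeneous by Lemma 7.1. Otherwise $G/H$ is $G_2/SU(3)$ or $Spin(7)/G_2$. Every symmetric subgroup acts on these spheres with cohomogeneity at most one, so the foliation is again homogeneous.

Suppose $H$ acts on the right. Then $H=K$, since both are maximal connected subgroups. So $N$ is one of the spaces in (3), and (6.2) holds with $v$ fixed by $K$.

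It remains to prove homogeneity for $\widetilde G_2(\mathbb R^{2n})$ with $n$ odd, for $G_2(\mathbb C^{2n})$ and for $E_6/Spin(10)U(1)$, and then to give the examples.

### Grassmannians of two-planes

Let $N$ be the Grassmannian of two-planes in $\mathbb K^{2n}$, oriented if $\mathbb K=\mathbb R$. Suppose $(\mathbb K,k)=(\mathbb R,2)$ or $(\mathbb C,1)$. Then $\psi=(1+f)/2$ is a Hermitian form in $x\wedge y$. For a unit vector $x$, define a self-adjoint operator $Q_x$ on $x^\perp$ by $\psi(x\wedge y)=\langle Q_xy,y\rangle$.

**Lemma 8.1.** *$Q_x$ is an orthogonal projection whose eigenspaces have real dimensions $m_\pm+1$.*

*Proof.* A normal vector, viewed as a map from the plane to its complement, has two equal singular values. Let $\vartheta$ be the common rotation angle along a normal geodesic. Then $t=4\vartheta$ and $\psi=\cos^22\vartheta$.

Both columns of $\nabla\psi$ have length $2|Q_xy-\psi y|$. Hence $|Q_xy-\psi y|^2=\psi(1-\psi)$, which says $Q_x^2=Q_x$. The submanifold of planes containing $x$ is transverse to $M_\pm$, and this gives the dimensions. ∎

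Consider $\widetilde G_2(\mathbb R^{2n})$. If $k=1$, the foliation is homogeneous by (II) and Lemma 7.1. If $k=2$, Lemma 8.1 splits $TS^{2n-1}$ into two subbundles of rank at least two. This is impossible for odd $n$ [St, §27].

**Remark 8.2.** For $\mathbb K=\mathbb R$, Lemma 8.1 says that $\psi$ is the sectional curvature of an Osserman curvature tensor. If $2n\ne16$, such a tensor has a Clifford structure by Nikolayevsky [Ni]. Then $\psi$ or $1-\psi$ equals $\sum_i\langle J_ix,y\rangle^2$, for anticommuting orthogonal complex structures $J_i$. Conversely, these functions are isoparametric by the computation in the examples below.

### The two remaining Hermitian spaces

Let $N$ be $G_2(\mathbb C^{2n})$ or $E_6/Spin(10)U(1)$. It has complex dimension $2\iota$, and $\iota$ is even. Label the focal manifolds so that $m_+\le m_-$.

We have $H^*(N;\mathbb Q)=\mathbb Q[\sigma,w]/(r,r')$, where $\sigma$ is the hyperplane class and $\deg r=2\iota+2<\deg r'$. For the exceptional space [CMP],
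$$r=\sigma(3w^2-6\sigma^4w+2\sigma^8),$$
and the second factor is irreducible over $\mathbb Q$.

*Step 1: $m_+=1$ and $[M_+]\ne0$.* Let $y$ be the generator of the minimal model of $N$ with $dy=r$. It is dual to $\pi_{2\iota+1}(G)\otimes\mathbb Q$.

By Lemma 5.2, in degrees at most $2\iota$ the space $H^*(F_-;\mathbb Q)$ has a basis $1,a,\zeta$ of degrees $0,m_+,2\iota$. Consider the relative Sullivan model of $M_-\to N$, whose homotopy fibre is $F_-$. By Proposition 4.1, applied to $F_-$, the coefficient of $y$ in $d\zeta$ is non-zero.

Suppose $m_+$ is even. The only other odd generator that can occur in $d\zeta$ is a generator $b$ whose differential is a monic quadratic polynomial in $a$. Then $d^2\zeta=0$ makes $r$ a multiple of $db$, which is absurd.

So $m_+$ is odd, and after scaling $d\zeta=y+aq$ with $q\in\mathbb Q[\sigma,w]$. Therefore $da$ is non-zero and divides $r$.

Now $m_+=1$ follows in each case.

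- For the exceptional space it follows from the factorization of $r$.
- For $k=2$ it is part of (T2).
- For $G_2(\mathbb C^{2n})$ with $k=1$, Lemma 8.1 gives a complex splitting of $T\mathbb CP^{2n-1}$. By [GHS], one summand of such a splitting is a line bundle.

Since $da\ne0$, the class $\sigma$ vanishes rationally on $M_-\simeq N\setminus M_+$. Hence $M_+$ is Poincaré dual to $\delta\sigma$ for an integer $\delta\neq0$. Here $M_+$ is orientable because it is simply connected.

If $k=2$, the normal bundle of $M_-$ is non-orientable. Since $H_1(M_-)=\mathbb Z/\delta$, the integer $\delta$ is then even. In both cases $|\delta|\ge k$.

*Step 2: homogeneity.* Fix the metric of $N$. The distance between the focal manifolds is proportional to $1/k$, and $m_-+1=2\iota/k$. Integrating (2.2) gives $\operatorname{vol}(M_+)=k\,\mathsf v$, where $\mathsf v$ depends only on $N$.

The cohomogeneity one action of $Sp(n)$, respectively $F_4$, on $N$ has $k=1$ and has a hyperplane section as a singular orbit. So $\mathsf v$ is the volume of a hyperplane section.

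Wirtinger's inequality gives $\operatorname{vol}(M_+)\ge|\delta|\mathsf v$. Equality must hold, so $M_+$ is a complex hypersurface, the zero set of a section $s$ of $\mathcal O(k)$.

By (6.2), $1-f$ is a Hermitian form in the sections of $\mathcal O(k)$. It vanishes to second order along $M_+$, so by polarization it is a multiple of $|s|^2$. The maximum set $M_-$ of $|s|^2$ is totally real. Hence $4\iota-2\iota/k\le2\iota$, and so $k=1$.

Now $u$ is a multiple of $s\bar s$. By (III) its stabilizer is symmetric, and Lemma 7.1 shows that the foliation is homogeneous.

### Inhomogeneous examples

*The space $\widetilde G_2(\mathbb R^{4n})$.* We imitate the Clifford constructions of [FKM] and of Cui and Wang (see [Wa]). For anticommuting orthogonal complex structures $J_i$, put $\ell_i=\langle J_ix,y\rangle$. These are eigenfunctions with a common eigenvalue, and
$$\langle\nabla\ell_i,\nabla\ell_j\rangle=2(\delta_{ij}-\ell_i\ell_j).$$
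So $\sum\ell_i^2$ is isoparametric. We take two structures $J_1,J_2$.

*The spaces $SO(2n)/U(n)$ and $SU(2n)/Sp(n)$.* Consider the fibrations
$$SO(2n)/U(n)=SO(2n-1)/U(n-1)\to S^{2n-2},$$
$$SU(2n)/Sp(n)=SU(2n-1)/Sp(n-1)\to\mathbb CP^{2n-2}.$$
The isotropy groups act irreducibly on the horizontal spaces. So, up to scale, these are Riemannian submersions with minimal fibres. We pull back $S^1\times S^{2n-4}$, respectively a tube around $\mathbb RP^{2n-2}$.

*The space $E_6/F_4\subset\mathbb C^{27}$.* Let $\ell$ be a linear coordinate of rank one. Both $\ell$ and $\ell^2$ are eigenfunctions. The function $\langle\nabla\ell,\nabla\bar\ell\rangle$ is a Hermitian form invariant under $Spin(10)U(1)$. Hence there are constants $b_0>0$, $b_1$, $b_2$ with
$$\langle\nabla\ell,\nabla\bar\ell\rangle=b_0\|\ell\|^2+b_1|\ell|^2,\qquad\langle\nabla\ell,\nabla\ell\rangle=b_2\ell^2 .$$
Polarize these identities on a complex plane of rank one elements, with orthonormal basis $\ell_1,\ell_2$. It follows that $|\ell_1|^2+|\ell_2|^2$ is isoparametric, with a zero set of codimension four.

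The table compares the multiplicities of these examples with those of the cohomogeneity one actions in [Ko].

| space | example | homogeneous foliations |
|---|---|---|
| $\widetilde G_2(\mathbb R^{4n})$ | $(1,4n-4)$ | $(1,4n-3)$, $(4n-3,4n-3)$, $(2,4n-5)$; also $(6,7)$ if $n=4$ |
| $SO(2n)/U(n)$ | $(1,2n-4)$ | $(2n-3,2n-3)$, $(2,2n-5)$; also $(1,5)$ if $n=4$ |
| $SU(2n)/Sp(n)$ | $(1,2n-3)$ | $(1,4n-5)$, $(5,4n-9)$ |
| $E_6/F_4$ | $(3,13)$ | $(1,15)$, $(5,11)$ |

So the examples are inhomogeneous, and Theorem A is proved. ∎

Corollary C follows. The rank one spaces, the spaces listed in Theorem A, and all simple groups other than $E_7$ and $E_8$ admit cohomogeneity one actions, while $E_7$ and $E_8$ do not occur in Theorem B.
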